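\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,esint}
\usepackage[margin=2.5cm]{geometry}
\usepackage{hyperref}
\allowdisplaybreaks
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\BB}{\mathbb B}
\newcommand{\n}{\mathbf n}
\newcommand{\pp}{\mathbf p}
\newcommand{\LL}{\mathcal L}
\newcommand{\DD}{\mathcal D}
\newcommand{\VV}{\mathcal V}
\newcommand{\GG}{\mathcal G}
\newcommand{\HH}{\mathcal H}
\newcommand{\UU}{\mathcal U}
\newcommand{\Ko}{\mathring K}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\,\mathrm d}
\DeclareMathOperator{\dive}{div}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator*{\esssup}{ess\,sup}

\begin{document}

\title[Planar Cahn--Hilliard systems with nonlinear diffusion]
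{On planar Cahn--Hilliard systems with nonlinear diffusion:\\
regularity for three components, blow-up for four}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the two-dimensional Cahn--Hilliard system for a mixture of $N$
components with logarithmic potential. The gradient energy and the mobility are
given by smooth positive definite matrices depending on the composition. Global
regularity was known for $N=2$, through a change of unknown which is not
available for systems. We prove that it holds for all such coefficients if and
only if $N\le3$. For ternary mixtures, weak solutions are unique, satisfy the
energy equality, become strong and strictly separated at once, and converge to a
single equilibrium when the energy is analytic. For any $N$, there is exactly one
weak solution with non-increasing energy, and it has finitely many singular
times. For $N\ge4$ singular times do occur: for every domain, mobility and
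potential, we construct a scalar gradient coefficient and a smooth datum whose
solution blows up in finite time.
\end{abstract}

\maketitle

\section{Introduction}

This paper is concerned with the Cahn--Hilliard system
\begin{align}
\label{CH1} \partial_t\phi&=\dive(B(\phi)\nabla\mu),\\
\label{CH2} \mu&=\LL(\phi)+\Psi'(\phi),\qquad
\LL(\phi):=-\dive(A(\phi)\nabla\phi)+\tfrac12A'(\phi)\nabla\phi:\nabla\phi,
\end{align}
which describes phase separation in a mixture of $N\ge2$ components. It is posed
in $\Omega\times(0,\infty)$, where $\Omega$ is either a bounded smooth domain of
$\R^2$ or a torus $\R^2/\ell\mathbb Z^2$, with
\begin{equation}\label{CH3}
\partial_\n\phi=\partial_\n\mu=0\ \text{ on }\partial\Omega\times(0,\infty),
\qquad \phi|_{t=0}=\phi_0 .
\end{equation}
On the torus the boundary conditions are void. We set $n=N-1$ and identify the
hyperplane $\{c_1+\dots+c_N=1\}$ isometrically with $\R^n$. The composition
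$\phi$ takes values in the Gibbs simplex $K=\{c_i\ge0,\ i=1,\dots,N\}\subset\R^n$,
whose interior is $\Ko$. The gradient coefficient $A$ and the mobility $B$ satisfy
\begin{equation}\label{AB}
A,B\in C^\infty(K;\R^{n\times n}),\qquad
A(c),\,B(c)\ \text{ symmetric and positive definite for all }c\in K,
\end{equation}
and $A'(\phi)\nabla\phi:\nabla\phi$ is the vector with Cartesian components
$(\partial_kA)(\phi)\nabla\phi:\nabla\phi$. The potential is of Flory--Huggins type,
\begin{equation}\label{Psi}
\Psi=F+P,\qquad F(c)=\sum_{i=1}^N\theta_i\,c_i\log c_i,\qquad
\theta_i>0,\quad P\in C^\infty(K).
\end{equation}
The flow preserves the spatial average $\overline\phi$ and dissipates the free energy
\[
E(\phi)=J(\phi)+\int_\Omega\Psi(\phi)\dd x,\qquad
J(\phi)=\frac12\int_\Omega A(\phi)\nabla\phi:\nabla\phi\dd x .
\]
Composition-dependent gradient terms are used, for instance, to give each pair of
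phases its own interfacial properties (see \cite{GNS,TZK} for models of this
kind). The functional $J$ is then non-convex in general.

For $N\ge3$ the theory has been developed mainly for constant $A$. If $B$ is
constant as well, well-posedness goes back to Elliott and Luckhaus \cite{EL},
while strict separation and convergence to equilibrium are proved in \cite{GGPS}.
For a variable mobility matrix, weak solutions were constructed in \cite{EG}, and
Barrett and Blowey \cite{BB} obtained uniqueness for sufficiently smooth data. Two
coupled order parameters with diagonal variable mobility are treated in \cite{GOW}.

Variable $A$ is well understood for binary mixtures. Schimperna and Paw\l ow
\cite{SP} proved existence, and uniqueness when $J$ is strictly convex. In two
dimensions, Conti, Galimberti, Gatti and Giorgini \cite{CGGG} showed, for constant
$A$ and variable $B$, that the bound $\phi\in L^4(0,T;H^2)$ yields uniqueness of
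weak solutions. Conti, Gatti, Giorgini and Schimperna \cite{CGGS} then obtained
uniqueness and global regularity for $N=2$ under \eqref{AB}, and convergence to
equilibrium for analytic $A$. See also \cite{CGR} for singular coefficients. The
$L^4(0,T;H^2)$ bound in \cite{CGGS} comes from the substitution
$\phi\mapsto\int^\phi\sqrt A$ of \cite{ADG}, which turns $J$ into the Dirichlet
integral. For $N\ge3$, the matrix $A$ is a Riemannian metric on $K$, and such a
substitution exists only if this metric is flat. To our knowledge, uniqueness and
global regularity under \eqref{AB} have remained open for every $N\ge3$.

We show that the answer depends on the number of components:
\begin{itemize}
\item Theorem \ref{T3}: for $N=3$, weak solutions are unique and globally regular,
whatever $A$ and $B$ are.
\item Theorem \ref{TN}: for any $N$, weak solutions with non-increasing energy are
unique, and they are regular except at finitely many times.
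\item Theorem \ref{T4}: for $N\ge4$, smooth data can blow up in finite time, even
if $A$ is a scalar function.
\end{itemize}

Let us describe the two main new points. The first is an elliptic inequality. Let
$H^2_\n$ be the space of $u\in H^2(\Omega;\R^n)$ with $\partial_\n u=0$, and set
\[
\DD=\big\{u\in H^2_\n:\ u\in\Ko\ \text{a.e.},\quad
\mu_u:=\LL(u)+\Psi'(u)\in H^1(\Omega)\big\}.
\]

\begin{theorem}[Second-order estimate]\label{TE}
Let $N\le3$. For every $M>0$ there is $C>0$ such that
\begin{equation}\label{key}
\|u\|_{H^2}^2\le C\big(1+\|\nabla\mu_u\|_{L^2}\big)
\qquad\text{for all }u\in\DD\text{ with }\|\nabla u\|_{L^2}\le M .
\end{equation}
\end{theorem}

Since $J$ is the harmonic map energy with target $(K,A)$, the obstruction to
\eqref{key} is bubbling. Harmonic spheres in a surface are holomorphic or
antiholomorphic (cf.\ \cite{EW}), so there are none in a triangle. However, the
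singular term $F'(u)$ need not disappear under rescaling, and so bubbles are not
known in advance to be harmonic. We deal with this through a stress identity in
which the Fenchel--Young gap of $F$ acts as a non-negative pressure.

The second point is the proof of blow-up. For the harmonic map flow, the first
examples \cite{CDY} rely on the maximum principle, which is missing here. We use
instead the principle, due to Qing and Tian \cite{QT} and Topping \cite{To} (see
\cite{LY} for a fourth-order flow), that a topologically protected bubble cannot
remain attached to a long neck. We prove the required no-neck statement directly.
Under Neumann conditions a bubble may leave through $\partial\Omega$, and a degree
argument over its initial position shows that this cannot always happen.

\subsection{Main results}
Assumptions \eqref{AB}--\eqref{Psi} are in force throughout. The finite energy
data are
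\[
\VV=\{u\in H^1(\Omega;\R^n):\ u\in K\text{ a.e.},\ \overline u\in\Ko\}.
\]
We write $H^{-1}$ for the dual of $H^1(\Omega)$. A \emph{weak solution} on $[0,T]$
is a pair
\[
\phi\in L^\infty(0,T;H^1)\cap H^1(0,T;H^{-1}),\qquad \mu\in L^2(0,T;H^1),
\]
such that, for a.e.\ $t$, we have $\phi(t)\in\Ko$ a.e., $F'(\phi(t))\in L^2(\Omega)$, and
\begin{align}
\label{W1}\langle\partial_t\phi,v\rangle&=-(B(\phi)\nabla\mu,\nabla v),\\
\label{W2}(\mu-\Psi'(\phi),v)&=\int_\Omega A(\phi)\nabla\phi:\nabla v
+\tfrac12\big(A'(\phi)\nabla\phi:\nabla\phi\big)\cdot v\dd x
\end{align}
for all $v\in H^1\cap L^\infty$. No energy inequality is required. We always use
the representative of $\phi$ which is weakly continuous in $H^1$, so that
$\phi(t)\in\VV$ for every $t$. A weak solution is \emph{regular} on $[0,T]$ if
$\phi\in L^4(0,T;H^2)$.

\begin{theorem}\label{T3}
Let $N\le3$, or let $N$ be arbitrary and $A$ constant. Let $\phi_0\in\VV$.
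\begin{enumerate}
\item \underline{Existence and uniqueness}: Problem \eqref{CH1}--\eqref{CH3} has
exactly one global weak solution, and it is regular on every $[0,T]$. Two
solutions with the same average satisfy
\[
\|\phi_1(t)-\phi_2(t)\|_{H^{-1}}\le Ce^{Ct}\|\phi_1(0)-\phi_2(0)\|_{H^{-1}},
\qquad t\ge0,
\]
where $C$ depends on the data only through a bound on their energies.
\item \underline{Energy equality}: We have $\phi\in C([0,\infty);H^1)$ and, for all $s\le t$,
\begin{equation}\label{EE}
E(\phi(t))+\int_s^t(B(\phi)\nabla\mu,\nabla\mu)\dd\tau=E(\phi(s)).
\end{equation}
\item \underline{Regularization and separation}: On $I=[\tau,\infty)$, for any $\tau>0$,
\begin{equation}\label{REG}
\phi\in L^\infty(I;H^3),\quad \mu\in L^\infty(I;H^1),\quad
\partial_t\phi\in L^2_{\rm loc}(I;H^1),\quad
\inf_{\overline\Omega\times I}\dist(\phi,\partial K)>0 .
\end{equation}
\item \underline{Convergence to equilibrium}: If $A$ and $P$ are real analytic in
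$\Ko$, then $\phi(t)\to\psi$ in $H^2$ as $t\to\infty$, where $\psi\in\DD$ and
$\mu_\psi$ is constant.
\end{enumerate}
\end{theorem}

\begin{theorem}\label{TN}
Let $N\ge2$ and $\phi_0\in\VV$.
\begin{enumerate}
\item \underline{Existence and uniqueness}: There is exactly one global weak
solution for which $t\mapsto E(\phi(t))$ is non-increasing.
\item \underline{Singular times}: There are $k\ge0$ and
$0=T_0<T_1<\dots<T_{k+1}=\infty$ such that $\phi$ is regular and satisfies
\eqref{EE} on compact subintervals of $[T_j,T_{j+1})$, and satisfies \eqref{REG} on
compact subintervals of $(T_j,T_{j+1})$. At each \emph{singular time}
$T_j$, $1\le j\le k$,
\[
\limsup_{t\uparrow T_j}\|\nabla\phi(t)\|_{L^4}=\infty,\qquad
E(\phi(T_j))\le\lim_{t\uparrow T_j}E(\phi(t))-\gamma_0,
\]
where $\gamma_0>0$ depends only on $\Omega$ and $A$.
\end{enumerate}
\end{theorem}

\begin{theorem}\label{T4}
Let $N\ge4$, and let $\Omega$, $B$ and $\Psi$ be arbitrary. Fix $m\in\Ko$, a closed
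ball $D\subset\Ko\setminus\{m\}$ and $T>0$. There are a smooth function $a$, with
$a=1$ outside $D$ and $1\le a\le L$ for an absolute constant $L$, and a datum
$\phi_0\in C^\infty(\overline\Omega;\Ko)$ with $\overline{\phi_0}=m$, such that for
$A=a\,\mathrm{Id}$ the solution of Theorem \ref{TN} has a singular time in $(0,T]$.
If $\Omega$ is a torus, the same is true for all data in an $H^1$-neighborhood of
$\phi_0$ in $\VV$.
\end{theorem}

\begin{remark}
By Theorem \ref{TN}, no global weak solution starting from this $\phi_0$ satisfies
\eqref{EE}. Replacing $\phi_0$ by $\phi(\tau)$, with $\tau>0$ small, gives blow-up
from a datum in $\DD$, which is thus compatible with the boundary condition for
$\phi$. We do not know whether, for $N\ge4$, there are weak solutions whose energy
fails to be monotone.
\end{remark}

\section{Mathematical setting}

\subsection{Function spaces}
We write $\|\cdot\|_p$ and $\|\cdot\|_{-1}$ for the norms of $L^p(\Omega)$ and
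$H^{-1}$, $(\cdot,\cdot)$ for the product of $L^2(\Omega)$, and $\BB_r(x)$ for
Euclidean balls. We extend $A$, $B$ and $P$ to smooth functions on $\R^n$, periodic
with respect to a large cubic lattice, with $A,B$ symmetric positive definite and
$A\ge a_0\,\mathrm{Id}$, $a_0>0$. For $2\le p<\infty$ we have
\begin{equation}\label{GN}
\|f\|_p\le C_p\|f\|_2^{2/p}\|f\|_{H^1}^{1-2/p},\qquad
\|f\|_p\le C\sqrt p\,\|f\|_{H^1}.
\end{equation}
For small $r$, a partition of unity at scale $r$ gives the localized form (cf.\ \cite{St})
\begin{equation}\label{loc}
\|f\|_4^4\le C\Big(\sup_{x\in\Omega}\int_{\Omega\cap\BB_r(x)}|f|^2\Big)
\big(\|\nabla f\|_2^2+r^{-2}\|f\|_2^2\big).
\end{equation}
If $\overline v=0$, then $\|v\|_2^2\le C\|v\|_{-1}\|\nabla v\|_2$, and so
$\|v\|_4^2\le C\|v\|_{-1}^{1/2}\|\nabla v\|_2^{3/2}$. Hence, if
$\|\nabla u\|_2\le M$ and $\delta>0$,
\begin{equation}\label{int}
\int_\Omega(1+|\nabla u|^2)|v|^2\dd x\le\delta\|\nabla v\|_2^2
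+C_{\delta,M}\big(1+\|u\|_{H^2}^4\big)\|v\|_{-1}^2 .
\end{equation}
If $u_k\rightharpoonup u$ in $H^1$, then $A(u_k)\nabla u\to A(u)\nabla u$ in $L^2$.
Expanding the square, we get
\begin{equation}\label{KK}
J(u_k)\ge J(u)+\frac{a_0}2\|u_k-u\|_{H^1}^2+o(1).
\end{equation}
The same holds for $E$ if the $u_k$ take values in $K$.

\subsection{Elliptic problems}
For $u\in H^2$ we can write $\LL(u)=-A(u)\Delta u+Q(u,\nabla u)$, where $Q$ is
quadratic in $\nabla u$ with smooth bounded coefficients, and $Q=0$ if $A$ is
constant. In particular,
\begin{equation}\label{Lb}
\|\LL(u)\|_2\le C(1+\|\nabla u\|_2)\|u\|_{H^2}.
\end{equation}
The stress tensor and the Hopf differential of $u$ are
\[
S_{\alpha\beta}(u)=A(u)\partial_\alpha u\cdot\partial_\beta u
-\tfrac12\delta_{\alpha\beta}A(u)\nabla u:\nabla u,\qquad \HH(u)=S_{11}(u)-iS_{12}(u).
\]
The matrix $S$ is symmetric and trace-free, with eigenvalues $\pm|\HH|$.
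Differentiation gives
\begin{equation}\label{divS}
(\dive S(u))_\alpha=-\LL(u)\cdot\partial_\alpha u,\qquad
2|\partial_{\bar z}\HH(u)|=|\dive S(u)| .
\end{equation}

The boundary will be handled by reflection. A \emph{chart} at
$x_0\in\overline\Omega$ is a map $\kappa:\BB_2\to\overline\Omega$ with
$\kappa(0)=x_0$, defined as follows. If $x_0\in\Omega$, it is a dilation. If
$x_0\in\partial\Omega$, then $\kappa(x)=\kappa_0(x_1,|x_2|)$, where $\kappa_0$ is a
conformal diffeomorphism of the upper half-disc onto a relative neighborhood of
$x_0$, smooth up to the boundary, which sends the diameter into $\partial\Omega$.
Finitely many sets $\kappa(\BB_1)$ cover $\overline\Omega$. If $u\in H^2_\n$, then
$u\circ\kappa\in H^2(\BB_2)$ and
\[
\Delta(u\circ\kappa)=j\,(\Delta u)\circ\kappa,\qquad
\LL(u\circ\kappa)=j\,\LL(u)\circ\kappa,
\]
where the conformal factor $j$ lies between two positive constants.

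\begin{lemma}\label{LH2}
Let $u\in H^1$ and $f\in L^2$ satisfy $\LL(u)=f$ in the sense of \eqref{W2}. Then
$u\in H^2_\n$. In particular, every weak solution satisfies $\phi(t)\in\DD$ for a.e.\ $t$.
\end{lemma}

\begin{proof}
By conformal invariance, and by splitting test functions into even and odd parts,
$u\circ\kappa$ solves an equation of the same form in $\BB_2$. The quotient of
$(\R^n,A)$ by the lattice is a closed manifold. Let $\mathcal I$ be an isometric
embedding of it into a Euclidean space. Then $w=\mathcal I\circ u\circ\kappa$ is an
$H^1$ map with tension field in $L^2$. As observed by Rivi\`ere \cite{Ri}, it
satisfies $-\Delta w=\Xi\cdot\nabla w+\tilde f$, with $\Xi\in L^2$ antisymmetric and
$\tilde f\in L^2$. By \cite[Theorem 1.1]{ST}, every $H^1$ solution of such a system
in a disc, with $\tilde f\in L^p$ and $1<p<2$, belongs to $W^{2,p}_{\rm loc}$.
Taking $p=4/3$, we find $\nabla u\in L^4(\Omega)$. Testing the equation with
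$A(u)^{-1}v$, we see that $u$ is a weak solution of the Neumann problem
$\Delta u=A(u)^{-1}(Q-f)\in L^2$.
\end{proof}

For $u$ measurable and $f\in H^{-1}$ with zero average, let $z=\GG_uf\in H^1$ be
the solution with zero average of
\[
(B(u)\nabla z,\nabla v)=\langle f,v\rangle\quad\forall\,v\in H^1,
\qquad\text{and set}\qquad \|f\|_{[u]}^2=\langle f,\GG_uf\rangle .
\]
The quantities $\|f\|_{[u]}$, $\|\nabla z\|_2$ and $\|f\|_{-1}$ are equivalent,
uniformly in $u$. By dominated convergence, $(u,f)\mapsto\GG_uf$ is continuous from
$L^2\times H^{-1}$ to $H^1$. Equation \eqref{W1} reads
$\mu-\overline\mu=-\GG_\phi\partial_t\phi$, so $\|\partial_t\phi\|_{-1}$ and
$\|\nabla\mu\|_2$ are equivalent.

\begin{lemma}\label{LG}
Let $u\in H^2$ with $\|\nabla u\|_2\le M$, let $f\in H^1$ with $\overline f=0$, and
let $z=\GG_uf$. Then
\[
\|B'(u)\nabla z:\nabla z\|_{H^1}+\|f\|_4\|\nabla z\|_4
\le C_M\Big(\big(1+\|u\|_{H^2}^2\big)\|f\|_{-1}^2+\|f\|_{-1}\|\nabla f\|_2\Big).
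\]
\end{lemma}

\begin{proof}
We may assume $\beta:=\|f\|_{-1}>0$. Set
$\Lambda=1+\|u\|_{H^2}+(\|\nabla f\|_2/\beta)^{1/2}$. By interpolation,
$\|f\|_2\le C\Lambda\beta$, $\|f\|_4\le C\Lambda^{3/2}\beta$ and
$\|\nabla u\|_p\le C\Lambda^{1-2/p}$. Since $B(u)$ is H\"older continuous, linear
theory gives $\nabla z\in L^p$ for all $p<\infty$. Moreover $\partial_\n z=0$ and
$|\Delta z|\le C(|f|+|\nabla u||\nabla z|)$. Therefore
\[
\|z\|_{H^2}\le C\Lambda\beta+C\Lambda^{1/2}\beta^{1/2}\|z\|_{H^2}^{1/2},
\]
whence $\|z\|_{H^2}\le C\Lambda\beta$ and $\|\nabla z\|_p\le C\Lambda^{1-2/p}\beta$.
It follows that
$\|z\|_{W^{2,4}}\le C(\|f\|_4+\|\nabla u\|_8\|\nabla z\|_8)\le C\Lambda^{3/2}\beta$.
The left-hand side of the claim is thus at most
\[
C\|\nabla u\|_6\|\nabla z\|_6^2+C\big(\|z\|_{W^{2,4}}+\|f\|_4\big)\|\nabla z\|_4
\le C\Lambda^2\beta^2.\qedhere
\]
\end{proof}

\section{The elliptic system}

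In this section $N$ is arbitrary. We first show that the elements of $\DD$ stay
away from $\partial K$. Set
$\DD_M=\{u\in\DD:\ \|u\|_{H^2}+\|\mu_u\|_{H^1}\le M\}$.

\begin{proposition}\label{Psep}
The set $\DD_M$ is weakly compact in $H^2$ and bounded in $H^3$. There is
$\delta_M>0$ such that $\dist(u(x),\partial K)\ge\delta_M$ for all $u\in\DD_M$ and
$x\in\overline\Omega$.
\end{proposition}

\begin{proof}
We start from the following fact: if $f\in H^1(\BB_1)$, then
\begin{equation}\label{small}
\int_{\BB_r}f^2\log\frac r{|x|}\dd x=o\Big(r^2\log\frac1r\Big)\qquad\text{as }r\to0 .
\end{equation}
Indeed, take $p=\log(1/r)$. By H\"older's inequality and \eqref{GN}, the integral is
at most $Cr^{2-2/p}\|f\|_{2p}^2\le Cr^2\log(1/r)\|f\|_{H^1}^2$. For bounded $f$ it
is $O(r^2)$, and \eqref{small} follows by density.

Let $u\in\DD$ and suppose that $u(x_0)\in\partial K$. Denote by $u_i$ the
concentrations of $u$, and by $e_i\in\R^n$ the gradient of the affine function
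$c\mapsto c_i$. Thus $F'(u)=\sum_j\theta_j(1+\log u_j)e_j$. The set
$I=\{i:u_i(x_0)=0\}$ is non-empty and has at most $n$ elements, so the vectors
$e_i$, $i\in I$, are linearly independent. Hence the continuous matrix
$G(x)=\big(A(u(x))^{-1}e_i\cdot e_j\big)_{i,j\in I}$ is positive definite. Let $\xi$
minimize $G(x_0)\xi\cdot\xi$ among the vectors with $\xi_i\ge0$ and $\sum\xi_i=1$.
Then $(G(x_0)\xi)_j\ge G(x_0)\xi\cdot\xi>0$ for every $j\in I$.

The function $w=\sum_{i\in I}\xi_iu_i$ is non-negative and vanishes at $x_0$. From
\begin{equation}\label{Du}
\Delta u=A(u)^{-1}\big(\Psi'(u)-\mu_u+Q(u,\nabla u)\big)
\end{equation}
we obtain, near $x_0$,
\[
-\Delta w\ge\sum_{j\in I}\theta_j(G\xi)_j|\log u_j|-Cf^2,
\qquad f:=1+|\mu_u|+|\nabla u|\in H^1 .
\]
Since $H^2\subset C^{1/2}$, we have $u_j\le C|x-x_0|^{1/2}$ for $j\in I$. In a chart
at $x_0$ this gives $-\Delta w\ge c\log(1/|x|)-Cf^2$ near the origin, with $c>0$.
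By Green's formula and \eqref{small},
\[
0=w(0)=\fint_{\partial\BB_r}w-\frac1{2\pi}\int_{\BB_r}\Delta w\,\log\frac r{|x|}\dd x
\ge\Big(\frac c4-o(1)\Big)r^2\log\frac1r ,
\]
which is absurd. Hence $u(\overline\Omega)\subset\Ko$.

Now let $u_k\in\DD_M$ and $u_k\rightharpoonup u$ in $H^2$. Then $u_k\to u$ uniformly,
$\LL(u_k)\rightharpoonup\LL(u)$ in $L^2$, and $F'(u_k)$ is bounded in $L^2$. Since
$|F'|\to\infty$ at $\partial K$, Fatou's lemma gives $u\in\Ko$ a.e. Thus
$F'(u_k)\rightharpoonup F'(u)$ in $L^2$, and $u\in\DD_M$. So $\DD_M$ is weakly compact
in $H^2$, hence compact in $C(\overline\Omega)$, and this yields $\delta_M$. Finally,
\eqref{Du} bounds $u$ in $W^{2,4}\subset W^{1,\infty}$. The right-hand side of
\eqref{Du} is then bounded in $H^1$, and $u$ is bounded in $H^3$.
\end{proof}

Extend $F$ by $+\infty$ outside $K$. For $h>0$, let
$F_h(c)=\min_{c'}\big(F(c')+|c-c'|^2/2h\big)$, and put $F_0=F$. For $h>0$ the
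function $F_h$ is convex with Lipschitz gradient, $F_h\ge\min F$, and
$F_h\uparrow F$ as $h\downarrow0$.

\begin{lemma}\label{Lb2}
Assume either that $h=0$ and $u\in\DD$, or that $h>0$ and $u\in H^2_\n$. Suppose that
$\mu=\LL(u)+F_h'(u)+P'(u)\in H^1$ and $\|u\|_{H^1}\le M$. The following bounds are
uniform in $h$.
\begin{itemize}
\item[(a)] $\|u\|_{H^2}^2\le C_0\|\nabla u\|_4^4+C_M(1+\|\nabla\mu\|_2)$, where
$C_0=C_0(\Omega,A)$ vanishes if $A$ is constant.
\item[(b)] There is $\eps_0=\eps_0(\Omega,A)>0$ such that, if $\mathcal K\subset H^1$ is
compact and $\dist_{H^1}(u,\mathcal K)\le\eps_0$, then
$\|u\|_{H^2}^2\le C_{\mathcal K}(1+\|\nabla\mu\|_2)$.
\item[(c)] If $\BB_\delta(\overline u)\subset K$, then
$\|F_h'(u)\|_2+\|\mu\|_{H^1}\le C_{M,\delta}(1+\|\nabla\mu\|_2+\|\LL(u)\|_2)$, with a
constant independent of $A$. If $h=0$, then also
$\|\mu\|_{H^1}\le C_{M,\delta,A}(1+\|\nabla\mu\|_2)$.
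\end{itemize}
\end{lemma}

\begin{proof}
(a) In both cases $F_h'(u)\in H^1$ and $\nabla F_h'(u):\nabla u\ge0$; for $h=0$ this
uses Proposition \ref{Psep}. Multiplying the equation by $-\Delta u$, we find
\[
a_0\|\Delta u\|_2^2\le\|Q\|_2\|\Delta u\|_2+\|\nabla\mu\|_2\|\nabla u\|_2+C\|\nabla u\|_2^2 ,
\]
and we conclude by the $H^2$ estimate for the Neumann Laplacian.

(b) There is a finite set of smooth functions, depending only on $\mathcal K$ and
$\eps_0$, one of which satisfies $\|u-w\|_{H^1}\le2\eps_0$. By \eqref{GN} applied to
$\nabla(u-w)$, we get $\|\nabla u\|_4^4\le C_\Omega\eps_0^2\|u\|_{H^2}^2+C_{\mathcal K}$.
It suffices to choose $\eps_0$ with $C_0C_\Omega\eps_0^2\le1/2$.

(c) The convexity inequality between $c$ and the points of $\BB_\delta(\overline u)$
gives $\delta|F_h'(c)|\le F_h'(c)\cdot(c-\overline u)+\max_KF-\min_KF$. We test the
equation with $u-\overline u$, and then integrate it over $\Omega$, to obtain
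\[
\|F_h'(u)\|_1+|\overline\mu|\le C\Big(1+\|\nabla\mu\|_2
+|(\LL(u),u-\overline u)|+\Big|\int_\Omega\LL(u)\dd x\Big|\Big).
\]
The first claim follows by Poincar\'e's inequality and by comparison in the equation.
If $h=0$, then $u$ is bounded, and an integration by parts bounds the last two terms
by $C\|\nabla u\|_2^2$.
\end{proof}

\section{A second-order estimate for three components}

This section contains the proof of Theorem \ref{TE}. The restriction $N\le3$ is only
used in the last step.

\smallskip
\textbf{Step 1. A stress identity with non-negative pressure.}
Let $F^*(p)=\max_{c\in K}(p\cdot c-F(c))$. Since $F$ is strictly convex, $F^*$ is
$C^1$, and $\nabla F^*$ takes values in $K$. For $u\in\DD$ set
\[
\nu=\LL(u)+F'(u)=\mu_u-P'(u),\qquad W=F(u)+F^*(\nu)-\nu\cdot u .
\]
Then $W\ge0$. Since $F(u)+F^*(F'(u))=F'(u)\cdot u$, we can also write
$W=F^*(\nu)-F^*(F'(u))-\LL(u)\cdot u$. As $F^*$ is Lipschitz,
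\begin{equation}\label{Wb}
0\le W\le C|\LL(u)| .
\end{equation}
By Proposition \ref{Psep} we have $W\in H^1$, and
$\partial_\alpha W=-\LL(u)\cdot\partial_\alpha u+(\nabla F^*(\nu)-u)\cdot\partial_\alpha\nu$.
Comparing with \eqref{divS}, we get $|\dive(S(u)-W\,\mathrm{Id})|\le C|\nabla\nu|$.
On $\partial\Omega$ the vector $S(u)\n$ is normal, because $\partial_\n u=0$. Hence
\begin{equation}\label{stress}
\Big|\int_\Omega S(u):\nabla X-W\dive X\dd x\Big|\le C\|\nabla\nu\|_2\|X\|_2
\end{equation}
for every smooth vector field $X$ tangent to $\partial\Omega$.

\smallskip
\textbf{Step 2. Rescaling.}
Suppose that \eqref{key} fails. Then there are $u_k\in\DD$ with
\[
\|\nabla u_k\|_2\le M,\qquad r_k:=\|u_k\|_{H^2}^{-1}\to0,\qquad r_k^2\|\nabla\nu_k\|_2\to0 .
\]
By Lemma \ref{Lb2}(a), $\|\nabla u_k\|_4^4\ge cr_k^{-2}$ for large $k$. By \eqref{loc},
there are points $x_k$ with $\int_{\Omega\cap\BB_{r_k}(x_k)}|\nabla u_k|^2\ge c>0$.
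Passing to a subsequence, $\dist(x_k,\partial\Omega)/r_k$ either tends to infinity or
stays bounded. In the second case we replace $x_k$ by the nearest boundary point and
rotate the axes so that the inner normal there is $(0,1)$. On
$\Omega_k=(\Omega-x_k)/r_k$ define
\[
U_k(x)=u_k(x_k+r_kx),\qquad \widetilde W_k(x)=r_k^2W_k(x_k+r_kx).
\]
The maps $U_k$ take values in $K$. By \eqref{Lb} and \eqref{Wb}, the functions
$\nabla U_k$, $\nabla^2U_k$ and $\widetilde W_k$ are bounded in $L^2(\Omega_k)$.
Inequality \eqref{stress} holds on $\Omega_k$ with right-hand side
$Cr_k^2\|\nabla\nu_k\|_2\|X\|_{L^2(\Omega_k)}$.

The sets $\Omega_k$ converge to $\Omega_\infty=\R^2$ in the first case and to
$\Omega_\infty=\{x_2>0\}$ in the second. In the latter, $\partial\Omega_k$ is locally
the graph of a function $\gamma_k$ tending to zero in $C^\infty_{\rm loc}$, and we
transport functions and tangent vector fields by
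$x\mapsto(x_1,x_2+\gamma_k(x_1))$. Along a subsequence, on bounded sets,
$U_k\to U$ weakly in $H^2$ and strongly in $H^1$, while
$\widetilde W_k\rightharpoonup W$ in $L^2$. The map $U$ is not constant,
$\nabla U\in L^2(\Omega_\infty)$, $0\le W\in L^2(\Omega_\infty)$, and
\begin{equation}\label{lim}
\int_{\Omega_\infty}S(U):\nabla X\dd x=\int_{\Omega_\infty}W\dive X\dd x
\end{equation}
for all $X\in C_c^\infty(\overline{\Omega_\infty};\R^2)$ tangent to the boundary.
In the half-plane case $\partial_2U=0$ on $\{x_2=0\}$, and we extend $U$ and $W$
evenly. The part of a vector field which is symmetric under the reflection is tangent
to $\{x_2=0\}$, and the antisymmetric part contributes nothing to \eqref{lim}. We may
therefore assume that $\Omega_\infty=\R^2$ and $U\in H^2_{\rm loc}(\R^2)$.

\smallskip
\textbf{Step 3. The limit is conformal.}
By approximation, \eqref{lim} holds for compactly supported Lipschitz fields. Take
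$X=\chi(x/R)\min\{1,\rho^2/|x|^2\}\,x$, where $R>\rho$ and $\chi\in C_c^\infty(\BB_2)$
equals $1$ on $\BB_1$. Since $S(U)$ is trace-free and $\dive(x/|x|^2)=0$ for $x\ne0$,
\[
2\int_{\BB_\rho}W\dd x\le C\int_{|x|>\rho}|\nabla U|^2\dd x+\frac{C\rho^2}R\|W\|_{L^2(\R^2)} .
\]
Let $R\to\infty$ and then $\rho\to\infty$. As $W\ge0$, we find $W=0$. Thus
$\dive S(U)=0$, and $\HH(U)$ is an entire function by \eqref{divS}. It is integrable,
hence zero.

\smallskip
\textbf{Step 4. Conclusion.}
If $n=1$, then $S(U)=0$ already forces $\nabla U=0$. Let $n=2$. By uniformization,
there is a smooth diffeomorphism $\Theta$ of $\R^2$ onto an open subset of
$\mathbb C$ which is conformal for the metric $A$. The map $w=\Theta\circ U$ is
bounded and belongs to $H^2_{\rm loc}$. The identity $\HH(U)=0$ says that
$\partial_zw=0$ or $\partial_{\bar z}w=0$ at almost every point. Both functions are in
$H^1_{\rm loc}$, and the gradient of a Sobolev function vanishes a.e.\ on its zero
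set. Therefore
\[
\Delta w=4\partial_{\bar z}(\partial_zw)=4\partial_z(\partial_{\bar z}w)=0
\quad\text{a.e. in }\R^2.
\]
By Liouville's theorem $w$ is constant, and so is $U$. This contradicts Step 2.
\hfill$\Box$

\section{Uniqueness of regular solutions}

Here $N$ is arbitrary. We measure the difference of two solutions in the norm
$\|\cdot\|_{[\phi_1]}$, as in \cite{BB}. That $L^4(0,T;H^2)$ regularity suffices for
this purpose was shown in the scalar case in \cite{CGGG,CGGS}. To a regular solution
we associate the weight
\[
g_\phi=1+\|\phi\|_{H^2}^4+\|\nabla\mu\|_2^2\in L^1(0,T).
\]

\begin{proposition}\label{Pst}
Let $\phi_1,\phi_2$ be regular solutions on $[0,T]$ with the same average and with
$\|\nabla\phi_i(t)\|_2\le M$. Then $\Phi=\phi_1-\phi_2$ satisfies, for $0\le s\le t\le T$,
\begin{equation}\label{stab}
\|\Phi(t)\|_{-1}^2+\int_s^t\|\nabla\Phi\|_2^2\dd\tau
\le C_M\|\Phi(s)\|_{-1}^2\exp\Big(C_M\int_s^t(g_{\phi_1}+g_{\phi_2})\dd\tau\Big).
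\end{equation}
\end{proposition}

\begin{proof}
Set $z=\GG_{\phi_1}\Phi$, $q=B'(\phi_1)\nabla z:\nabla z$,
$Y=\|\Phi\|_{[\phi_1]}^2$ and $g=g_{\phi_1}+g_{\phi_2}$. The function $Y$ is
continuous, since $\phi_i\in C([0,T];L^2)$. We claim that
\begin{equation}\label{chain}
Y'=2\langle\partial_t\Phi,z\rangle-\langle\partial_t\phi_1,q\rangle\in L^1(0,T).
\end{equation}
If $\phi_1$ and $\Phi$ are replaced by their mollifications in time, this follows by
differentiating the equation for $z$. Now remove the mollification, on a compact
subinterval of $(0,T)$. The time derivatives converge strongly in $L^2(H^{-1})$. The
functions $z$ converge in $L^2(H^1)$, so the functions $q$ converge in $L^1(L^1)$. By
Lemma \ref{LG} and the $L^4(H^2)$ bound, the latter are bounded in $L^2(H^1)$ and
hence converge weakly in that space. This proves \eqref{chain}.

By \eqref{W1} and the symmetry of $B$,
\[
\tfrac12Y'+(\mu_1-\mu_2,\Phi)
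=-\big((B(\phi_1)-B(\phi_2))\nabla\mu_2,\nabla z\big)-\tfrac12\langle\partial_t\phi_1,q\rangle .
\]
By Lemma \ref{LG}, the right-hand side is at most
\[
Cg^{1/2}\big(\|\Phi\|_4\|\nabla z\|_4+\|q\|_{H^1}\big)
\le Cg^{1/2}\big(g^{1/2}Y+Y^{1/2}\|\nabla\Phi\|_2\big)
\le\frac{a_0}4\|\nabla\Phi\|_2^2+CgY .
\]
Put $G=1+|\nabla\phi_1|+|\nabla\phi_2|$. From \eqref{W2}, the monotonicity of $F'$
and \eqref{int}, we infer
\[
(\mu_1-\mu_2,\Phi)\ge a_0\|\nabla\Phi\|_2^2-C\int_\Omega G|\Phi||\nabla\Phi|+G^2|\Phi|^2\dd x
\ge\frac{a_0}2\|\nabla\Phi\|_2^2-CgY .
\]
Thus $Y'+\frac{a_0}2\|\nabla\Phi\|_2^2\le CgY$, and Gronwall's lemma gives \eqref{stab}.
\end{proof}

Call $s$ a \emph{good time} if $\phi$ is differentiable at $s$ as an $H^{-1}$-valued
map, $\phi(s)\in\DD$, and \eqref{W1}--\eqref{W2} hold at $s$. Almost every time is good.
Apply \eqref{stab} to $\phi(\cdot+\delta)$ and $\phi$, divide by $\delta^2$, and let
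$\delta\downarrow0$. If $\phi$ is regular on $[s,T]$ and $s$ is good, we obtain
\begin{equation}\label{shift}
\esssup_{s<t<T}\|\nabla\mu(t)\|_2^2+\int_s^T\|\nabla\partial_t\phi\|_2^2\dd t
\le C_M\|\nabla\mu(s)\|_2^2\exp\Big(C_M\int_s^Tg_\phi\dd t\Big).
\end{equation}

\section{Existence and global regularity}

\subsection{Local regular solutions}

\begin{proposition}\label{Pex}
For every $\phi_0\in\VV$ there are $T>0$ and a regular solution on $[0,T]$ with
$\phi(0)=\phi_0$.
\end{proposition}

\begin{proof}
Let $h>0$, and let $E_h$ be the energy with $F_h$ in place of $F$. Starting from
$\phi^0=\phi_0$, choose by the direct method a minimizer $\phi^j$ of
\[
u\mapsto E_h(u)+\frac1{2h}\|u-\phi^{j-1}\|_{[\phi^{j-1}]}^2
\qquad\text{on }\{u\in H^1:\ \overline u=\overline{\phi_0}\}.
\]
The Euler--Lagrange equation provides $\mu^j\in H^1$ such that, in the weak sense,
\[
\frac{\phi^j-\phi^{j-1}}h=\dive(B(\phi^{j-1})\nabla\mu^j),\qquad
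\mu^j=\LL(\phi^j)+F_h'(\phi^j)+P'(\phi^j).
\]
By Lemma \ref{LH2}, $\phi^j\in H^2_\n$ for $j\ge1$. Comparison with $\phi^{j-1}$ gives
\[
E_h(\phi^j)+\frac h2\sum_{i=1}^j(B(\phi^{i-1})\nabla\mu^i,\nabla\mu^i)\le E(\phi_0).
\]
Consequently,
\begin{equation}\label{disc}
\|\phi^j\|_{H^1}\le C,\qquad h\sum_i\|\nabla\mu^i\|_2^2\le C,\qquad
\|\phi^j-\phi^i\|_{-1}\le C(|j-i|h)^{1/2}.
\end{equation}

We claim that there is $T>0$ such that $\|\phi^j-\phi_0\|_{H^1}\le\eps_0$ whenever
$jh\le2T$. Indeed, let $u_k$ be the $j_k$-th iterate for the step $h_k$, with
$j_k\ge1$ and $j_kh_k\to0$. By \eqref{disc}, $u_k\rightharpoonup\phi_0$ in $H^1$. The
monotonicity of $F_h$ in $h$ yields $\liminf\int F_{h_k}(u_k)\ge\int F(\phi_0)$. Thus
$\limsup J(u_k)\le J(\phi_0)$, and $u_k\to\phi_0$ in $H^1$ by \eqref{KK}. The claim
follows.

Let $\phi_h=\phi^j$ and $\mu_h=\mu^j$ on $((j-1)h,jh]$. By Lemma \ref{Lb2}(b),(c) with
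$\mathcal K=\{\phi_0\}$, for $h\le T$ the functions $\phi_h$, $\mu_h$ and
$F_h'(\phi_h)$ are bounded in $L^4(0,T;H^2)$, $L^2(0,T;H^1)$ and $L^2(0,T;L^2)$,
respectively. Along a sequence $h\to0$ they converge weakly to some $\phi$, $\mu$ and
$\xi$. By \eqref{disc} and the Arzel\`a--Ascoli theorem, $\phi_h\to\phi$ in
$L^\infty(0,T;L^2)$, and hence in $L^2(0,T;H^1)$ by interpolation. Since $F_h'$ is the
Yosida approximation of $\partial F$, we have $\xi\in\partial F(\phi)$ a.e. As
$\partial F$ is empty outside $\Ko$, this means that $\phi\in\Ko$ and $\xi=F'(\phi)$
a.e. These convergences allow us to pass to the limit in both equations.
\end{proof}

\subsection{Energy equality}

\begin{proposition}\label{Pen}
Let $\phi$ be regular on $[0,T]$.
\begin{itemize}
\item[(a)] We have $\phi\in C([0,T];H^1)$, the equality \eqref{EE} holds on $[0,T]$,
and \eqref{REG} holds on $[\tau,T]$ for every $\tau\in(0,T)$.
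\item[(b)] If $\phi^k$ are regular on $[0,T]$, have the same average as $\phi$, and
$\phi^k(0)\to\phi(0)$ in $H^1$, then $\phi^k\to\phi$ in $C([0,T];H^1)$.
\end{itemize}
\end{proposition}

\begin{proof}
(a) Let $u\in\DD$ and $w\in\VV$ have the same average, and set $v=w-u$. Then
\begin{align*}
J(w)-J(u)-(\LL(u),v)=\int_\Omega&\tfrac12A(w)\nabla v:\nabla v+(A(w)-A(u))\nabla u:\nabla v\\
&+\tfrac12\big(A(w)-A(u)-A'(u)v\big)\nabla u:\nabla u\dd x .
\end{align*}
By \eqref{int} and the convexity of $F$, for every good $t$ and every $s$ we deduce
\begin{equation}\label{semi}
E(\phi(s))-E(\phi(t))\ge(\mu(t),\phi(s)-\phi(t))-Cg_\phi(t)\|\phi(s)-\phi(t)\|_{-1}^2 .
\end{equation}
Since $\partial_t\phi\in L^2(0,T;H^{-1})$, we have
$\|\phi(s)-\phi(t)\|_{-1}^2=o(|s-t|)$ uniformly. Take $s=t\pm\delta$, divide by
$\delta$, integrate against a non-negative test function of $t$, and let
$\delta\downarrow0$. The two signs together give
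\[
\frac{\mathrm d}{\mathrm dt}E(\phi)=\langle\partial_t\phi,\mu\rangle
=-(B(\phi)\nabla\mu,\nabla\mu)
\]
in the sense of distributions. Hence $E(\phi)$ agrees a.e.\ with an absolutely
continuous function $\widetilde E$. Fix $s\in[0,T]$. Weak continuity and \eqref{KK}
give $E(\phi(s))\le\widetilde E(s)$. As $g_\phi$ is integrable, there are good times
$t_k\to s$ with $E(\phi(t_k))=\widetilde E(t_k)$ and $|t_k-s|g_\phi(t_k)\to0$. For
$t=t_k$ the right-hand side of \eqref{semi} tends to zero, so
$E(\phi(s))\ge\widetilde E(s)$. This proves \eqref{EE}, and continuity in $H^1$ follows
from \eqref{KK}.

By \eqref{shift}, $\nabla\mu\in L^\infty(\tau,T;L^2)$ and
$\partial_t\phi\in L^2(\tau,T;H^1)$. Lemma \ref{Lb2}(b),(c), with
$\mathcal K=\phi([0,T])$, shows that $\phi(t)$ lies in a fixed set $\DD_M$ for a.e.\
$t\in[\tau,T]$. By Proposition \ref{Psep} this holds for all such $t$, and
\eqref{REG} follows.

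(b) Let $\tau_k\le T$ be the largest time such that
$\|\phi^k-\phi\|_{H^1}\le\eps_0$ on $[0,\tau_k]$. By \eqref{EE} and
Lemma \ref{Lb2}(b), the integrals $\int_0^{\tau_k}g_{\phi^k}$ are bounded. Hence
$\sup_{[0,\tau_k]}\|\phi^k-\phi\|_{-1}\to0$ by \eqref{stab}. Let $t_k\le\tau_k$ with
$t_k\to t$, so that $\phi^k(t_k)\rightharpoonup\phi(t)$ in $H^1$. By \eqref{W1},
\[
(B(\phi^k)\nabla\mu^k,\nabla\mu^k)\ge-2\langle\partial_t\phi^k,\mu\rangle-(B(\phi^k)\nabla\mu,\nabla\mu).
\]
For $t'<t$, the integral of the right-hand side over $(0,t')$ converges to that of
$(B(\phi)\nabla\mu,\nabla\mu)$. The energy equalities therefore give
$\limsup E(\phi^k(t_k))\le E(\phi(t))$, and $\phi^k(t_k)\to\phi(t)$ in $H^1$ by
\eqref{KK}. The same argument applies to any subsequence. Thus
$\sup_{[0,\tau_k]}\|\phi^k-\phi\|_{H^1}\to0$, which forces $\tau_k=T$ for large $k$.
\end{proof}

\subsection{Proof of Theorem \ref{TN}}
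By Propositions \ref{Pst} and \ref{Pex}, there is a maximal interval $[0,T_1)$
carrying a solution which is regular on compact subintervals. Assume $T_1<\infty$. By
\eqref{EE} and the last claim of Lemma \ref{Lb2}(c), $\phi$ is a weak solution on
$[0,T_1]$, with $\phi(t)\rightharpoonup\phi(T_1)\in\VV$. It is not regular on
$[0,T_1]$, since otherwise Proposition \ref{Pex} would extend it. By
Lemma \ref{Lb2}(a), $\|\nabla\phi(t)\|_4$ is then unbounded as $t\uparrow T_1$. By
Lemma \ref{Lb2}(b),
\[
\limsup_{t\uparrow T_1}\|\phi(t)-\phi(T_1)\|_{H^1}\ge\eps_0 .
\]
In view of \eqref{KK}, the energy drops at $T_1$ by at least $\gamma_0=a_0\eps_0^2/2$.
We restart from $\phi(T_1)$ and iterate. Since $E$ is bounded from below, only finitely
many restarts are needed. With Proposition \ref{Pen}(a), this proves existence and
part (2).

Now let $\phi$ be any weak solution with non-increasing energy, and let $s\ge0$. By
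weak continuity and \eqref{KK}, $\phi(t)\to\phi(s)$ in $H^1$ as $t\downarrow s$. By
Lemmas \ref{LH2} and \ref{Lb2}(b), $\phi$ is regular on $[s,s+\delta]$ for some
$\delta>0$. Hence, by \eqref{stab}, two such solutions which agree at $s$ also agree on
a right neighborhood of $s$. The set of times at which they agree is closed, and
uniqueness follows.
\hfill$\Box$

\subsection{Proof of Theorem \ref{T3}, parts (1)--(3)}
Inequality \eqref{key} holds by Theorem \ref{TE} if $N\le3$, and by
Lemma \ref{Lb2}(a) if $A$ is constant. Together with Lemma \ref{LH2}, it shows that
every weak solution on $[0,T]$ is regular. Existence follows from Theorem \ref{TN},
uniqueness from \eqref{stab}, and part (2) from Proposition \ref{Pen}(a). By
\eqref{EE} and \eqref{key},
\[
\sup_{t\ge0}\|\nabla\phi(t)\|_2+\int_0^\infty\|\nabla\mu\|_2^2\dd t\le C,\qquad
\int_s^tg_\phi\dd\tau\le C(1+t-s),
\]
where $C$ depends on $\phi_0$ only through a bound on $E(\phi_0)$. This gives the
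estimate in part (1). Finally, let $0<\tau\le1$ and $t\ge\tau$. There is a good time
$s\in(t-\tau,t)$ with $\|\nabla\mu(s)\|_2^2\le C/\tau$. Applying \eqref{shift} on
$[s,t+1]$, we bound $\nabla\mu$ in $L^\infty(\tau,\infty;L^2)$. By \eqref{key} and
Lemma \ref{Lb2}(c), $\phi(t)$ stays in a fixed set $\DD_M$ for $t\ge\tau$.
Part (3) now follows from Proposition \ref{Psep}.
\hfill$\Box$

\section{Convergence to equilibrium}

We prove part (4) of Theorem \ref{T3} by Simon's method \cite{Si}. As in the scalar
case \cite{CGGS}, the gradient inequality is set in $H^2$. We use the following
special case of \cite[Theorem 2]{FM}.

\smallskip
\emph{Let $X$ be a Banach space, densely and continuously embedded in a Hilbert space
$H$. Let $\mathcal F$ be a $C^2$ function near $0\in X$ whose $H$-gradient
$\mathcal M$ is an analytic map into $H$. Assume that $\mathcal M(0)=0$ and that
$\mathcal M'(0):X\to H$ is Fredholm of index zero. Then there are
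$\vartheta\in[1/2,1)$ and $C,\sigma>0$ such that
$|\mathcal F(v)-\mathcal F(0)|^\vartheta\le C\|\mathcal M(v)\|_H$ for $\|v\|_X<\sigma$.}
\smallskip

By \eqref{REG}, the orbit $\{\phi(t):t\ge1\}$ is relatively compact in $H^2$. On its
closure, the topologies of $H^2$ and $H^{-1}$ coincide. By \eqref{EE}, there are good
times $t_k\to\infty$ with $\|\nabla\mu(t_k)\|_2\to0$ and $\phi(t_k)\to\psi$ in $H^2$.
Then $\psi\in\DD$, $\mu_\psi$ is constant, and $E(\phi(t))\downarrow E(\psi)$.

Let $X$ and $H$ be the subspaces of $H^2_\n$ and $L^2$ of functions with zero average,
and let $\mathbb P$ be the orthogonal projection onto $H$. The gradient of
$\mathcal F(v)=E(\psi+v)$ is
\[
\mathcal M(v)=\mathbb P\big(-A(u)\Delta u+Q(u,\nabla u)+\Psi'(u)\big),\qquad u=\psi+v .
\]
Since $\psi(\overline\Omega)$ is a compact subset of $\Ko$, composition with a function
analytic in $\Ko$ is analytic near $\psi$ in $C(\overline\Omega)$. The remaining
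operations in $\mathcal M$ are bounded and multilinear, so $\mathcal M$ is analytic.
Moreover $\mathcal M'(0)v=-\mathbb P(A(\psi)\Delta v)+\mathcal Rv$, where
$\|\mathcal Rv\|_2\le C\|v\|_{W^{1,4}}$, so that $\mathcal R:X\to H$ is compact. The
map $\Delta:X\to H$ is an isomorphism, and so is the coercive operator
$f\mapsto\mathbb P(A(\psi)f)$ on $H$. Hence $\mathcal M'(0)$ is Fredholm of index zero.

If $E(\phi(t))=E(\psi)$ for some $t$, the solution is stationary from then on and we
are done. Otherwise, as long as $\|\phi-\psi\|_{H^2}<\sigma$, the gradient inequality
and \eqref{EE} give
\[
-\frac{\mathrm d}{\mathrm dt}\big(E(\phi)-E(\psi)\big)^{1-\vartheta}
\ge c\,\frac{\|\nabla\mu\|_2^2}{\|\mu-\overline\mu\|_2}\ge c\|\partial_t\phi\|_{-1}.
\]
Thus, from $t_k$ until the first exit from that ball,
\[
\|\phi(t)-\psi\|_{-1}\le\|\phi(t_k)-\psi\|_{-1}+C\big(E(\phi(t_k))-E(\psi)\big)^{1-\vartheta}.
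\]
The right-hand side tends to zero as $k\to\infty$. Since the two topologies coincide,
there is no exit for large $k$, and $\phi(t)\to\psi$ in $H^2$.
\hfill$\Box$

\section{Finite-time blow-up for four or more components}

We now prove Theorem \ref{T4}, so $n\ge3$. The coefficient $a$ will depend on a small
parameter $\eps$. Unless stated otherwise, constants are independent of $\eps$.

\subsection{The coefficient}
Place the origin of $\R^n$ at the center of $D$, let $2\varrho$ be the radius of $D$,
and write $c=(c',c'')\in\R^{n-2}\times\R^2$. Choose a smooth function $\eta$, constant
near $0$, with $0\le\eta'\le1$ and $\eta(s)=s-\varrho$ for $s\ge\varrho/2$. The map
\[
\Pi:\R^n\to\R^3,\qquad \Pi(c)=(\eta(|c'|),c''),
\]
is smooth and $1$-Lipschitz, and $|\Pi|\ge\varrho/2$ outside $D$. The affine isometry
$\iota(z)=(\varrho+z_1,0,\dots,0,z_2,z_3)$ from $\R^3$ into $\R^n$ satisfies
$\Pi(\iota(z))=z$ for $|z|\le\varrho/2$.

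Let $\omega$ be the pull-back under $z\mapsto z/|z|$ of the area form of
$\mathbb S^2$, normalized to have total mass one. Thus $|\omega(z)|=(4\pi|z|^2)^{-1}$.
We remove its singularity by averaging over the center of projection, a device also
used in \cite{HL}. Fix $\chi\in C_c^\infty(\BB_1;[0,1])$ with $\chi=1$ on
$\BB_{1/2}$. For $y\in\BB_{1/4}\subset\R^3$, let $\omega_y$ be the pull-back of
$\omega$ under $z\mapsto z-\chi(z)y$. Then $\omega_y=\omega$ for $|z|\ge1$. Since
$|z-\chi(z)y|\ge|z-y|/3$, we have $|\omega_y(z)|\le C|z-y|^{-2}$. Hence, with
$\fint$ denoting the average over $y\in\BB_{1/4}$, the form
$\widehat\omega=\fint\omega_y\dd y$ is bounded and uniformly continuous, and
\[
\fint|\omega_y(z)|\dd y\le\frac{C_*}{4\pi}\qquad\text{for all }z\in\R^3,
\]
with an absolute constant $C_*\ge1$. Set $L=100\,C_*$. Fix a smooth non-increasing
function $\alpha$, equal to $L$ on $[0,1]$ and to $1$ on $[11/10,\infty)$. For
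$\eps<\varrho/4$ we define
\[
a(c)=\alpha\big(|\Pi(c)|/\eps\big),\qquad A=a\,\mathrm{Id}\quad\text{on }K.
\]
Then $1\le a\le L$, $a=1$ outside $D$, and $|\nabla a|\le C/\eps$.

For $u\in H^1$ let $v=\Pi(u)/\eps$, and introduce the densities
\[
e(u)=\frac{a(u)|\nabla u|^2}{8\pi\eps^2},\qquad
q_y(u)=\omega_y(v)(\partial_1v,\partial_2v),\qquad
q(u)=\widehat\omega(v)(\partial_1v,\partial_2v).
\]
The map $q:H^1\to L^1$ is continuous. Note that
$|\partial_1v||\partial_2v|\le4\pi e(u)/a(u)$. Where $|v|\ge1$, we have $q_y=q$ and
$|q|\le e/|v|^2$. Where $|v|<1$, we have $a(u)=L$, and so $\fint|q_y|\dd y\le e/100$.
In all cases,
\begin{equation}\label{qe}
|q(u)|\le e(u),\qquad\fint|q_y(u)-q(u)|\dd y\le\frac{e(u)}{50}.
\end{equation}
We will work in the set
\[
\UU_\eps=\Big\{u\in\VV:\ \int_\Omega e(u)\dd x<\frac32,\ \ |\overline u-m|<\eps\Big\}.
\]
By Poincar\'e's inequality, $\|u-m\|_{H^1}\le C\eps$ for $u\in\UU_\eps$.

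\subsection{A topological constraint}
Fix a smooth map $\sigma:\R^2\to\mathbb S^2$ of degree one, equal to a constant $\pp$
outside $\BB_1$, with $\frac1{8\pi}\int|\nabla\sigma|^2<1.02$. Such a map is obtained
by cutting off a concentrated inverse stereographic projection. Fix also a disc
$\BB_{2r}(x_*)\subset\Omega$, and set
\[
\zeta(x)=\sigma\Big(\frac{x-x_*}r\Big)-\pp,\qquad
Z(u)=\pp+\int_\Omega\zeta\,q(u)\dd x\in\R^3 .
\]

\begin{lemma}\label{Lq}
If $\eps$ is small and $u\in\UU_\eps$, then $|Z(u)|\ge3/4$. If $\Omega$ is a torus,
then also $\dist\big(\int_\Omega q(u),\mathbb Z\big)\le1/20$.
\end{lemma}

\begin{proof}
The constraint $u\in K$ will not be used, so by density we may assume that $u$ is
smooth. Take a square grid whose mesh is independent of $\eps$ and so small that the
cells have diameter less than $r$ and $\zeta$ oscillates by at most $1/10$ on each of
them. Let $Q_i$ be the cells meeting $\BB_r(x_*)$, or all the cells if $\Omega$ is a
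torus. By Fubini's theorem, we can translate the grid so that
\[
\sum_i\int_{\partial Q_i}|\nabla u|^2+|u-m|^2\le C\eps^2 .
\]
Then $|u-m|\le C\eps$ on $\partial Q_i$. For small $\eps$ we thus have $u\notin D$ and
$|v|\ge1$ there, and the closed curve $v/|v|=\Pi(u)/|\Pi(u)|$, restricted to
$\partial Q_i$, has length at most $C\eps$.

The image of $v$ is a null set in $\R^3$. For $y$ outside it,
$(v-\chi(v)y)/|v-\chi(v)y|$ is a smooth map from $Q_i$ to $\mathbb S^2$ whose boundary
value is that short curve. Its normalized signed area is $\int_{Q_i}q_y(u)$. Closing
it with a geodesic cone, we obtain a map with integer degree, and so
$\dist\big(\int_{Q_i}q_y(u),\mathbb Z\big)\le C\eps^2$. Let $k_i$ be an integer
nearest to $\int_{Q_i}q(u)$. Averaging over $y$ and using \eqref{qe}, we get
\[
\sum_i\Big|\int_{Q_i}q(u)\dd x-k_i\Big|\le\frac3{100}+C\eps^2\le\frac1{20}.
\]
This proves the claim for the torus. It also gives
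$\sum|k_i|\le\frac32+\frac1{20}$, that is, $\sum|k_i|\le1$. If $x_i\in Q_i$, then
\[
\Big|Z(u)-\pp-\sum_ik_i\zeta(x_i)\Big|\le\frac1{10}\cdot\frac32+2\cdot\frac1{20}=\frac14 .
\]
The vector $\pp+\sum k_i\zeta(x_i)$ has the form $\pp$, $s$ or $2\pp-s$ with $|s|=1$.
Its length is therefore at least one.
\end{proof}

\subsection{Absence of necks}
Fix $r_0\in(0,1]$ such that $\overline{\BB_{2r_0}(m)}\cap D=\emptyset$.

\begin{lemma}\label{Ln}
Given $M>0$, the following holds for small $\eps$. If $u\in\UU_\eps\cap\DD$ and
$\|\nabla\mu_u\|_2\le M\eps$, then $\|u-m\|_\infty<r_0$.
\end{lemma}

\begin{proof}
By Proposition \ref{Psep}, $u\in H^3\subset C^1(\overline\Omega)$ and $u$ is separated
from $\partial K$. Here $\LL(u)=-\dive(a(u)\nabla u)+\frac12\nabla a(u)|\nabla u|^2$,
and $\nabla a$ is supported in $D$, where $F'$ is bounded. As $F$ is convex,
integration by parts gives
\[
\Big|\int_\Omega\LL(u)\dd x\Big|\le C\eps,\qquad(\LL(u),F'(u))\ge-C\eps .
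\]
The function $\nu=\LL(u)+F'(u)$ satisfies $\|\nu-\overline\nu\|_2\le C\eps$, and
$|\overline\nu|\le C(1+\|\LL(u)\|_2)$ by Lemma \ref{Lb2}(c). Therefore
\[
\|\LL(u)\|_2^2=(\LL(u),\nu-\overline\nu)+\overline\nu\cdot\int_\Omega\LL(u)\dd x-(\LL(u),F'(u))
\le C\eps(1+\|\LL(u)\|_2),
\]
and so $\|\LL(u)\|_2\le C\eps^{1/2}$.

Suppose that the claim fails. Since $\|u-m\|_2\le C\eps$ and $\Omega$ is connected,
$|u-m|=r_0$ at some point. Pull $u$ back by one of finitely many fixed charts, keeping
the same name, so that this point becomes $x_0\in\BB_1$. By \eqref{divS}, both
$\HH=\HH(u)$ and $\partial_{\bar z}\HH$ have norm at most $C\eps$ in $L^1(\BB_2)$. We
apply the Cauchy--Pompeiu formula to the product of $\HH$ with a cut-off function.
Since $1/|x|\in L^{3/2}_{\rm loc}$, we obtain
\[
\|\HH\|_{L^{3/2}(\BB_{3/2})}\le C\eps .
\]
Define
\[
\rho=\big(|u-u(x_0)|^2+|x-x_0|^{1/2}\big)^{1/2},\qquad
O=\{\rho<r_0/2\}\subset\BB_{1/16}(x_0).
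\]
On $O$ we have $r_0/2<|u-m|<2r_0$. Hence $|O|\le C\eps^2$, and $a(u)=1$ and
$\Delta u=-\LL(u)$ on $O$. Locally in $O\setminus\{x_0\}$ we can write $\rho=|w|$, where
\[
w=\big(u-u(x_0),\,(x-x_0)^{1/4}\big)\in\R^n\times\mathbb C
\]
and the root is a holomorphic branch. The last component is harmonic and conformal.
So $|\Delta w|=|\LL(u)|$, and the matrix $(\partial_\alpha w\cdot\partial_\beta w)$ has
eigenvalues $\frac12|\nabla w|^2\pm|\HH|$. In particular
$|\nabla\rho|^2\le\frac12|\nabla w|^2+|\HH|$, and
\begin{equation}\label{sub}
\Delta\log\rho=\frac{w\cdot\Delta w+|\nabla w|^2-2|\nabla\rho|^2}{\rho^2}
\ge-\frac{|\LL(u)|}{|x-x_0|^{1/4}}-\frac{2|\HH|}{|x-x_0|^{1/2}} .
\end{equation}
Since $u$ is Lipschitz, the flux of $\nabla\log\rho$ through $\partial\BB_\delta(x_0)$
tends to $\pi/2$ as $\delta\to0$. Let $\varphi\in C_c^\infty([0,r_0/2);[0,1])$ equal
$1$ near $0$. Multiply \eqref{sub} by $\varphi(\rho)$, integrate by parts over
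$O\setminus\BB_\delta(x_0)$, and let $\delta\to0$. By H\"older's inequality,
\[
\frac\pi2\le C\int_O|\nabla\rho|^2\dd x+C\|\LL(u)\|_{L^2(O)}+C\|\HH\|_{L^{3/2}(O)} .
\]
Finally, $|\nabla\rho|^2\le|\nabla w|^2\le|\nabla u|^2+C|x-x_0|^{-3/2}$, so the integral
is at most $C\eps^2+C|O|^{1/4}$. We reach $\pi/2\le C\eps^{1/2}$, which is false for
small $\eps$.
\end{proof}

\begin{lemma}\label{Ld}
There is $T_*>0$ such that, for $T\in(0,T_*]$ and $\eps$ small depending on $T$, the
following holds. Let $\phi$ be a regular solution on $[0,T]$ with
\begin{equation}\label{data}
\int_\Omega e(\phi_0)\dd x<\frac54,\qquad\|\phi_0-m\|_2<\eps^2 .
\end{equation}
Then $\phi(t)\in\UU_\eps$ for all $t\in[0,T]$, and $\|q(\phi(T))\|_1\le1/4$.
\end{lemma}

\begin{proof}
Set
\[
X=\max_{0\le t\le T}\Big(J(\phi(t))+\int_0^t(B(\phi)\nabla\mu,\nabla\mu)\dd\tau\Big).
\]
Since $a\ge1$, we have
$\|\phi(t)-\phi_0\|_2^2\le C\|\phi(t)-\phi_0\|_{-1}\|\nabla(\phi(t)-\phi_0)\|_2\le C\sqrt T\,X$.
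On $K$, the function $\Psi$ differs from its tangent plane at $m$ by at most
$C|c-m|^2$. By \eqref{EE} and the conservation of mass,
\[
X\le J(\phi_0)+C\max_{0\le t\le T}\|\phi(t)-m\|_2^2\le5\pi\eps^2+C\eps^4+C_1\sqrt T\,X .
\]
Choose $T_*$ with $C_1\sqrt{T_*}\le1/10$. For small $\eps$ we get $X<6\pi\eps^2$, which
proves the first claim.

In particular, there is a good time $s\in(0,T)$ with
$\|\nabla\mu(s)\|_2\le C\eps/\sqrt T$. By Lemma \ref{Ln}, $\|\phi(s)-m\|_\infty<r_0$.
By \eqref{REG}, $\phi$ is continuous on $\overline\Omega\times[s,T]$. Let
$t_1\in(s,T]$ be the largest time such that $\|\phi-m\|_\infty\le2r_0$ on $[s,t_1]$.
On this interval $\phi$ avoids $D$, so it is a regular solution of the system with
$A=\mathrm{Id}$, which does not involve $\eps$. Lemma \ref{Lb2}(a), with $C_0=0$, bounds
$\int_s^{t_1}g_\phi$ independently of $\eps$. Then \eqref{shift} gives
$\|\nabla\mu\|_2\le M\eps$ a.e.\ in $(s,t_1)$, with $M$ independent of $\eps$. By
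Lemma \ref{Ln} again, $\|\phi-m\|_\infty\le r_0$ on $[s,t_1]$, and therefore $t_1=T$.

Since $\phi(T)$ avoids $D$, the corresponding function $v$ satisfies
$|v|\ge\varrho/(2\eps)$. From $|q|\le e/|v|^2$ we conclude that
$\|q(\phi(T))\|_1\le C\eps^2$.
\end{proof}

\subsection{Proof of Theorem \ref{T4}}
We may assume $T\le T_*$. Fix $\eps$ so small that Lemmas \ref{Lq} and \ref{Ld} apply.
This fixes the coefficient $a$.

\smallskip
\textbf{Step 1. The initial data.}
Let $\beta:\R\to[0,1]$ be smooth, with $\beta=0$ on $(-\infty,1]$ and $\beta=1$ on
$[2,\infty)$. Put $c_*=\iota(\frac{11}{10}\eps\pp)$. For small $\lambda>0$ define on
$\R^2$
\[
U(x)=\begin{cases}
\iota\big(\frac{11}{10}\eps\,\sigma(x/\lambda^2)\big),&|x|\le\lambda^2,\\[3pt]
m+\beta\Big(\dfrac{\log|x|}{\log\lambda}\Big)(c_*-m),&|x|\ge\lambda^2 .
\end{cases}
\]
This is a bubble joined to $m$ by a straight neck. The map $U$ is smooth, equals $m$
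for $|x|\ge\lambda$, and takes values in the convex hull of $D\cup\{m\}$, which is a
compact subset of $\Ko$. For $|x|\le\lambda^2$ we have $|v|=11/10$ and $a(U)=1$. Hence,
for small $\lambda$,
\[
\int_{\R^2}e(U)\dd x\le1.21\cdot1.02+\frac{C_\eps}{|\log\lambda|}<1.24 .
\]
Outside $\BB_{\lambda^2}$ the matrix $\nabla U$ has rank at most one. So $q(U)$ is
supported in $\overline{\BB_{\lambda^2}}$, and its integral is $\deg\sigma=1$.

For $\xi\in\R^2$ let $u^\xi=U(\cdot-\xi)|_\Omega+b_\xi$, where the constant
$b_\xi=O(\lambda^2)$ is chosen so that $\overline{u^\xi}=m$. On the torus we use the
periodic version of $U$. The map $\xi\mapsto u^\xi$ is continuous into $H^1$. Recall
that $a$, $\nabla\Pi$ and $\widehat\omega$ are uniformly continuous. We can therefore
fix $\lambda$ so small that every $u^\xi$ belongs to $C^\infty(\overline\Omega;\Ko)$
and satisfies \eqref{data}, together with
\begin{equation}\label{start}
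\int_\Omega q(u^\xi)\dd x>\frac12\quad\text{on the torus},\qquad
\Big|Z(u^\xi)-\sigma\Big(\frac{\xi-x_*}r\Big)\Big|<\frac12\quad\text{in a bounded domain}.
\end{equation}

\smallskip
\textbf{Step 2. The torus.}
Any $\phi_0\in\VV$ close enough to $u^0$ in $H^1$ satisfies \eqref{data} and
$\int_\Omega q(\phi_0)>1/2$. Suppose that its solution has no singular time in
$(0,T]$, so that it is regular on $[0,T]$. The function
$t\mapsto\int_\Omega q(\phi(t))$ is continuous by Proposition \ref{Pen}(a). By
Lemmas \ref{Lq} and \ref{Ld}, it never equals $1/2$, and it is at most $1/4$ at $t=T$.
This is impossible.

\smallskip
\textbf{Step 3. Bounded domains.}
Let $\phi^\xi$ be the solution with datum $u^\xi$. For large $|\xi|$ we have
$u^\xi\equiv m$, and so $\phi^\xi\equiv m$. We may thus let $\xi$ range over the sphere
$\R^2\cup\{\infty\}$. Suppose that every $\phi^\xi$ is regular on $[0,T]$. By
Proposition \ref{Pen}, the map
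\[
(\R^2\cup\{\infty\})\times[0,T]\ni(\xi,t)\longmapsto Z(\phi^\xi(t))
\]
is continuous. By Lemmas \ref{Lq} and \ref{Ld}, it takes values in
$\R^3\setminus\{0\}$. At $t=0$ it is homotopic there to a map of degree one, by
\eqref{start}. At $t=T$ we have
$|Z(\phi^\xi(T))-\pp|\le2\|q(\phi^\xi(T))\|_1\le1/2$, so it is homotopic to a constant.
This contradiction shows that some $\phi^\xi$ has a singular time in $(0,T]$.
\hfill$\Box$

\end{document}
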